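\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathbb G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fS}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}

\title[Eigenfunctions on $\T^d$]{Eigenfunctions on $\T^d$: loss-free $L^p$ bounds and their sharp constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the largest $L^p$ norm of an $L^2$-normalised Laplace eigenfunction on $\T^d=\R^d/\Z^d$, $d\geq4$. For $p>2(d-1)/(d-3)$ we obtain an asymptotic formula, whose leading constant is the product of the Fourier restriction constants of the sphere over all completions of $\Q$. For $d\geq 5$ this proves the discrete restriction conjecture in that range with no $\eps$-loss; this was previously known for $p>2d/(d-4)$. We also show that the conjectured bound with an $\eps$-loss, at any exponent $p_0\geq 2d/(d-2)$, implies the asymptotic formula at all larger exponents.
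\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{$L^p$ norms of toral eigenfunctions}
Let $d\geq4$. For a positive integer $m$ put
\[
\lambda=\sqrt m,\qquad \cE=\cE_m:=\{\mu\in\Z^d:|\mu|^2=m\},\qquad \cN:=|\cE|.
\]
The eigenfunctions of $-\Delta$ on $\T^d$ with eigenvalue $4\pi^2m$ are the sums
\begin{equation}\label{eigen}
f(x)=\sum_{\mu\in\cE}a_\mu e(\mu\cdot x),\qquad e(t):=e^{2\pi it}.
\end{equation}
How strongly they can concentrate is measured by
\[
M_p(m):=\sup_{f\neq0}\frac{\|f\|_p}{\|f\|_2}.
\]

We call $m$ {\bf admissible} if $d\geq5$, or if $d=4$ and $8\nmid m$. Nothing is lost by this restriction: if $d=4$ and $8\mid m$, then $\cE_m=2\cE_{m/4}$ and $M_p(m)=M_p(m/4)$. For admissible $m$ it is classical that
\begin{equation}\label{count}
\lambda^{d-2}\ll\cN\ll_\eps\lambda^{d-2+\eps},
\end{equation}
and the $\eps$ may be dropped when $d\geq5$.

The critical exponent of the problem is
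\[
p_*:=\frac{2d}{d-2}.
\]
Bourgain's {\em discrete restriction conjecture} \cite{B1} predicts that
\begin{equation}\label{lossy}
M_p(m)\ll_{\eps}\lambda^{\frac{d-2}2-\frac dp+\eps}\qquad\text{for every }\eps>0
\end{equation}
when $p\geq p_*$. For $d\geq5$ and $p>p_*$ one expects the loss-free bound
\begin{equation}\label{lossfree}
M_p(m)\ll\lambda^{\frac{d-2}2-\frac dp},
\end{equation}
see \cite{Pe}. The choice $a_\mu=1$ shows that \eqref{lossfree} would be best possible.

\subsection{Local restriction constants}
Let $\sigma$ be the uniform probability measure on the unit sphere of $\R^d$, and set
\[
R_\infty(p):=\sup_{g\neq0}\frac{\|\widehat{g\sigma}\|_{L^p(\R^d)}}{\|g\|_{L^2(\sigma)}},
\qquad \widehat{g\sigma}(y)=\int g(u)e(u\cdot y)\,d\sigma(u).
\]
By the Stein--Tomas theorem \cite{To}, this is finite for $p>2(d+1)/(d-1)$, and in particular for $p>p_*$.

There is a similar constant for each prime $\ell$. Let $\nu_\ell$ be the weak limit, as $j\to\infty$, of the uniform probability measure on
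\[
\{s\in\Z_\ell^d:\ s_1^2+\dots+s_d^2\equiv m\bmod \ell^j\}.
\]
The limit exists by Section \ref{prelim}. Give the dual group $\Gamma_\ell:=(\Q_\ell/\Z_\ell)^d$ its counting measure, and set
\[
R_\ell(p,m):=\sup_{g\neq0}\frac{\|\widehat{g\nu_\ell}\|_{L^p(\Gamma_\ell)}}{\|g\|_{L^2(\nu_\ell)}},
\qquad \widehat{g\nu_\ell}(\theta)=\int g(s)e(s\cdot\theta)\,d\nu_\ell(s).
\]
\begin{defin}
The {\bf global restriction constant} is
\[
\fc_p(m):=R_\infty(p)\prod_\ell R_\ell(p,m).
\]
\end{defin}

\subsection{Prior work on this problem}
On $\T^2$, Cooke \cite{Co} and Zygmund \cite{Zy} bounded the $L^4$ norms of normalised eigenfunctions independently of the eigenvalue. In dimension $d\geq4$, Bourgain \cite{B1} proved \eqref{lossy} for $p\geq2(d+1)/(d-3)$. Bourgain and Demeter lowered the exponent to $2d/(d-3)$ in \cite{BD1}, and then obtained the following result by means of decoupling.
\begin{thm}[{\cite[Section 2]{BD2}}]\label{BD}
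For $d\geq4$, the estimate \eqref{lossy} holds for all $p\geq2(d-1)/(d-3)$.
\end{thm}
The first loss-free result in these dimensions is due to Pezzi \cite{Pe}. He proved \eqref{lossfree} for
\begin{equation}\label{pezzi}
d\geq5,\qquad p>\frac{2d}{d-4},
\end{equation}
together with bounds carrying a logarithmic loss in a wider range.

For the discrete paraboloid, an estimate with an $\eps$-loss is known to imply loss-free estimates at all larger exponents; see Bourgain \cite{B2} and Killip and Vi\c san \cite{KV}. We establish the same principle for the sphere, and we also identify the limiting constant.

\subsection{Statement of main results}
\begin{thm}\label{main}
Let $d\geq4$ and $2(d-1)/(d-3)<p<\infty$. As $m\to\infty$ through admissible values,
\begin{equation}\label{asymp}
M_p(m)=\big(\fc_p(m)+o(1)\big)\,\cN^{1/2}\lambda^{-d/p},
\end{equation}
where $\fc_p(m)\asymp1$. In particular, \eqref{lossfree} holds for $d\geq5$ and $p>2(d-1)/(d-3)$.
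\end{thm}
On $\T^5$, for instance, the range $p>10$ in \eqref{pezzi} becomes $p>4$. On $\T^4$ we obtain the exact order of $M_p(m)$ for $p>6$; it involves the sum of the divisors of $m$, through $\cN$. Taking $p=4$ in \eqref{lossfree} gives the following bound, for which \eqref{pezzi} requires $d\geq9$.
\begin{cor}[Additive energy]
Let $d\geq6$ and $A\subseteq\cE$. The equation $\mu_1+\mu_2=\mu_3+\mu_4$ has $O(\lambda^{d-4}|A|^2)$ solutions in $A$.
\end{cor}

The claim $\fc_p(m)\asymp1$ comes from an estimate for the Euler factors, valid in the whole supercritical range.
\begin{prop}[Euler product]\label{euler}
Let $p_*<r<\infty$ and $\gamma=\frac{d-2}2-\frac dr>0$. Uniformly in the prime $\ell$ and in admissible $m$,
\[
1\leq R_\ell(r,m)\leq1+O(\ell^{-1-r\gamma}).
\]
Hence $\fc_r(m)\asymp1$.
\end{prop}

The formula \eqref{asymp} is a case of a more general implication.
\begin{thm}[Removal of the loss]\label{removal}
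Let $d\geq4$, and suppose that \eqref{lossy} holds at some exponent $p_0\geq p_*$. Then \eqref{asymp} holds for all $p_0<p<\infty$. The lower bound in \eqref{asymp} holds unconditionally for all $p_*<p<\infty$.
\end{thm}
\begin{proof}[Proof of Theorem \ref{main}]
Combine Theorems \ref{BD} and \ref{removal} with Proposition \ref{euler}.
\end{proof}

The main input for Theorem \ref{removal} is an unconditional count of the high peaks of an eigenfunction. Note that $|f|\leq\cN^{1/2}\|f\|_2$ everywhere.
\begin{thm}[Large values]\label{large}
Let $d\geq4$ and $r>p_*$. There exists $c=c(d,r)>0$ with the following property. Let $m$ be admissible, let $f$ be as in \eqref{eigen} with $\|f\|_2=1$, and let $\lambda^{-c}\leq\eta\leq1$. Then every $\lambda^{-1}$-separated subset of
\[
\{x\in\T^d:|f(x)|\geq\eta\,\cN^{1/2}\}
\]
has $O(\eta^{-r})$ elements.
\end{thm}

{\bf Remark.} We do not prove the full conjecture. For $p_*<p\leq2(d-1)/(d-3)$, Theorem \ref{removal} only reduces \eqref{lossfree} and \eqref{asymp} to the estimate \eqref{lossy} at $p=p_*$.

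Theorem \ref{large} fails for $r<p_*$. Indeed, fix an odd prime $q$ and let $m\to\infty$ through odd multiples of $q^2$. The normalised sum of $e(\mu\cdot x)$ over $\mu\in q\cE_{m/q^2}$ has $q^d$ peaks of relative height $\eta\asymp q^{-(d-2)/2}$. In Section \ref{critical} we also show that, for even $d$, the bound \eqref{lossfree} is false at $p=p_*$.

\subsection{Outline of the paper}
Near a rational point, the normalised kernel of the projection onto the eigenspace is close to a product of Fourier transforms of real and $\ell$-adic spheres. This product lives on the group $\G=\R^d\times(\Q/\Z)^d$, where the associated restriction inequality has best constant $\fc_p(m)$. These facts are collected in Section \ref{kernelsec}.

To use the inequality, we lift the peaks of an eigenfunction from $\T^d$ to $\G$. A long chain of peaks, with successive differences close to rationals of small denominator, may close up in the torus without closing up in $\G$. In Section \ref{largesec} we get round this obstruction by selecting, from any $n$ peaks, at least $n^{1-1/h}$ which form non-interacting clusters of radius at most $h$. Each cluster can be lifted, and Theorem \ref{large} follows.

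Theorem \ref{removal} is proved in Section \ref{removalsec}, and Proposition \ref{euler} in Appendix \ref{localsec}.

Several of the ingredients are borrowed. The clusters are selected by the ball-growing procedure of Awerbuch \cite{Aw}. Splitting a level set into weakly interacting pieces is in the spirit of Tao's $\eps$-removal lemma \cite{Ta}. The first step in the appendix is the Stein--Tomas argument, which was carried out over finite fields in \cite{MT} and over the rings $\Z/N\Z$ in \cite{HW}.

\vspace{0.3cm}
{\bf Notation.} From now on $m$ is admissible and $\ell$ is a prime. The constants implied by $O$, $\ll$ and $\asymp$ may depend on $d$, $\eps$ and the Lebesgue exponents, but never on $m$ or $\ell$. We write $p'$ for the exponent dual to $p$, and $|s|^2=s_1^2+\dots+s_d^2$ over any ring. The group $\Gamma:=(\Q/\Z)^d=\bigoplus_\ell\Gamma_\ell$ carries counting measure. For $\theta\in\Gamma$ we denote its order by $\ord\theta$ and its components by $\theta_\ell$.

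\section{Lattice points on spheres and the limiting kernel}\label{kernelsec}
\subsection{Preliminary results about the local measures}\label{prelim}
Let $c_q(n)=\sum_{a\in(\Z/q\Z)^\times}e(an/q)$ be the Ramanujan sum. For $\theta\in\Gamma$ define
\[
K_q(\theta):=\int_{\prod_\ell\Z_\ell^d}c_q(|s|^2-m)\,e(s\cdot\theta)\,ds,
\]
where $ds$ is the Haar probability measure. This vanishes unless $q\theta=0$, and
\[
K_q(b/q)=q^{-d}\sum_{a\in(\Z/q\Z)^\times}\ \sum_{s\in(\Z/q\Z)^d}e\Big(\frac{a(|s|^2-m)+b\cdot s}q\Big).
\]
The usual bound for quadratic Gauss sums gives
\begin{equation}\label{gauss}
\|K_q\|_\infty\leq2^{d/2}q^{1-d/2}.
\end{equation}
Write $q=2^vq_1$ with $q_1$ odd. We use multiplicativity, the bound \eqref{gauss} at the prime $2$, and the Weil and Sali\'e bounds at the odd primes. This gives (cf.\ \cite{Ma})
\[
\|K_q\|_\infty\ll2^{v(1-d/2)}q_1^{(1-d)/2+\eps}\gcd(q_1,m)^{1/2}.
\]
Since $d\geq4$, it follows that
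\begin{equation}\label{tail}
\sum_{q\geq1}q^{1/4}\|K_q\|_\infty\ll\sum_{g\mid m}g^{1/2}\sum_{g\mid q_1}q_1^{-5/4+\eps}\ll\lambda^\eps.
\end{equation}

Recall that $\sum_{q\mid n}c_q(t)=n\mathbf 1_{n\mid t}$. The measure $\ell^j\mathbf 1_{\{|s|^2\equiv m\bmod\ell^j\}}\,ds$ on $\Z_\ell^d$ therefore has Fourier transform $\sum_{i\leq j}K_{\ell^i}$. By \eqref{gauss}, these measures converge weakly to a measure of total mass
\begin{equation}\label{density}
\fS_\ell=\sum_{i\geq0}K_{\ell^i}(0)=1+O(\ell^{-1}).
\end{equation}
For admissible $m$ the congruence $|s|^2\equiv m$ has a primitive solution modulo $8$ and modulo every odd prime. Hensel's lemma then bounds each $\fS_\ell$ below independently of $m$. Together with \eqref{density}, this shows that $\fS_\ell\asymp1$ uniformly. Thus $\nu_\ell$ exists, and its Fourier transform is
\begin{equation}\label{kappal}
\kappa_\ell:=\widehat{\nu_\ell}=\fS_\ell^{-1}\sum_{i\geq0}K_{\ell^i}.
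\end{equation}

Put $\nu=\bigotimes_\ell\nu_\ell$ and $\fS=\prod_\ell\fS_\ell$. By multiplicativity and \eqref{tail}, the function $\kappa(\theta):=\widehat\nu(\theta)=\prod_\ell\kappa_\ell(\theta_\ell)$ satisfies
\begin{equation}\label{series}
\sum_{q\geq1}K_q(\theta)=\fS\,\kappa(\theta).
\end{equation}
If $\ord\theta=\ell^j$, then $\kappa_\ell(\theta)\ll\ell^{-j(d-2)/2}$ by \eqref{gauss} and \eqref{kappal}. Multiplying these bounds and using the divisor bound, we find
\begin{equation}\label{kappadecay}
\kappa(\theta)\ll(\ord\theta)^{-1/2},\qquad\theta\in\Gamma.
\end{equation}

\subsection{Approximation of the kernel}
Let $\G:=\R^d\times\Gamma$. We will compare the functions
\[
\rho(x):=\frac1{\cN}\sum_{\mu\in\cE}e(\mu\cdot x)\quad\text{on }\T^d,
\qquad
k(y,\theta):=\widehat\sigma(y)\kappa(\theta)\quad\text{on }\G,
\]
by means of the homomorphism
\[
\pi:\G\to\T^d,\qquad\pi(y,\theta)=\frac y\lambda+\theta.
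\]
For $Q\geq1$ let $B(Q):=\{(y,\theta)\in\G:|y|\leq Q,\ \ord\theta\leq Q\}$. From \eqref{kappadecay} and the estimate $\widehat\sigma(y)\ll|y|^{-(d-1)/2}$ we obtain
\begin{equation}\label{kdecay}
k(z)\ll Q^{-1/2},\qquad z\notin B(Q).
\end{equation}

We quote the following output of the circle method, with a weakened error term. It goes back to Magyar, Stein and Wainger \cite{MSW} for $d\geq5$. The version below, which uses Kloosterman's refinement, is due to Magyar.
\begin{thm}[\cite{Ma}]\label{magyar}
Let $d\geq4$. There are a constant $C_d>0$ and a smooth function $\psi$, supported in $(-\frac12,\frac12)^d$ and equal to $1$ near the origin, such that uniformly in $x$
\[
\frac{\cN\rho(x)}{C_d\lambda^{d-2}}=\sum_{q\leq\lambda}\sum_{b\in\Z^d}K_q(b/q)\,\psi(qx-b)\,\widehat\sigma\big(\lambda(x-b/q)\big)+O(\lambda^{-1/4}).
\]
\end{thm}

\begin{lemma}\label{arcs}
Let $1\leq Q\leq\lambda^{1/4}$. Then
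\begin{align*}
\rho(\pi(z))&=k(z)+O(\lambda^\eps Q^{-1/4})&&\text{for }z\in B(Q),\\
\rho(x)&=O(\lambda^\eps Q^{-1/4})&&\text{for }x\notin\pi(B(Q)).
\end{align*}
\end{lemma}
\begin{proof}
We may assume that $\lambda$ is large. In Theorem \ref{magyar}, at most one $b$ contributes for each $q$. By \eqref{tail}, the terms with $q>Q$ sum to $O(\lambda^\eps Q^{-1/4})$. By \eqref{tail} and the decay of $\widehat\sigma$, so do the terms with $|x-b/q|>Q/\lambda$. If $x\notin\pi(B(Q))$ there are no other terms, and the second claim follows from \eqref{count}.

Now let $x=y/\lambda+\theta$ with $z=(y,\theta)\in B(Q)$, where we represent $\theta$ by a vector in $\Q^d$. Each remaining term has $q\leq Q$ and $|b/q-\theta|\leq2Q/\lambda<Q^{-2}$, so $b/q=\theta$. It also has $|qx-b|\leq\lambda^{-1/2}$, so $\psi(qx-b)=1$. The remaining terms therefore add up to $\widehat\sigma(y)\sum_{q\leq Q}K_q(\theta)$. By \eqref{tail} and \eqref{series},
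\[
\frac{\cN\rho(\pi(z))}{C_d\lambda^{d-2}}=\fS\,k(z)+O(\lambda^\eps Q^{-1/4}).
\]
Subtract $k(z)$ times the same formula at the origin. Since $|k(z)|\leq1$, the first claim follows from \eqref{count}.
\end{proof}

\subsection{Restriction on $\G$}
We call $Z\subset\G$ {\em separated} if any two distinct points $(y,\theta)$, $(y',\theta)$ of $Z$ with the same second coordinate satisfy $|y-y'|\geq1$.
\begin{lemma}\label{global}
Let $p_*<r<\infty$.

(i) Convolution with $k$ maps $L^{r'}(\G)$ to $L^r(\G)$, with norm
\[
\sup_{\|u\|_{r'}=1}\langle k*u,u\rangle=\fc_r(m)^2.
\]

(ii) If $Z\subset\G$ is finite and separated, and $|c_z|=1$ for all $z\in Z$, then
\[
\sum_{z,z'\in Z}c_z\overline{c_{z'}}\,k(z-z')\ll|Z|^{2/r'}.
\]
\end{lemma}
\begin{proof}[Proof of Lemma \ref{global} assuming Proposition \ref{euler}]
For $g\in L^2(\sigma\otimes\nu)$ let
\[
Tg(y,\theta)=\iint g(u,s)\,e(u\cdot y+s\cdot\theta)\,d\sigma(u)\,d\nu(s).
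\]
Convolution with $k$ is the operator $TT^*$. For (i) it thus suffices to show that $\|T\|_{2\to r}=\fc_r(m)$.

Norms from $L^2$ to $L^r$ are multiplicative under tensor products (cf.\ \cite{Be}). Indeed, as $r\geq2$, Minkowski's inequality gives
\[
\|(T_1\otimes T_2)g\|_{r}\leq\|T_2\|\,\|T_1g\|_{L^r_1L^2_2}\leq\|T_2\|\,\|T_1g\|_{L^2_2L^r_1}\leq\|T_1\|\|T_2\|\,\|g\|_2,
\]
where the subscripts indicate the variable. Product functions give the reverse inequality.

Let $S$ be a finite set of primes. On $\R^d\times\bigoplus_{\ell\in S}\Gamma_\ell$, the function $Tg$ depends only on the average of $g$ over the coordinates $s_\ell$ with $\ell\notin S$. The norm of $T$ as a map into $L^r$ of this subgroup is therefore $R_\infty(r)\prod_{\ell\in S}R_\ell(r,m)$. Letting $S$ increase proves (i).

For (ii), note that $Tg(\cdot,\theta)$ has spectrum in the unit ball, so it is reproduced by convolution with a fixed Schwartz function $\chi$. By H\"older's inequality,
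\[
|Tg(y,\theta)|^r\ll\int|Tg(y',\theta)|^r\,|\chi(y-y')|\,dy'.
\]
Summing over $Z$ and using Proposition \ref{euler}, we get $\sum_{z\in Z}|Tg(z)|^r\ll\|Tg\|_r^r\ll\|g\|_2^r$. The dual of this inequality gives (ii).
\end{proof}

\section{The proof of Theorem \ref{large}}\label{largesec}
\subsection{Lifting a cluster}
Fix an integer $h\geq1$ and set
\[
Q:=\lambda^{1/(10h)}.
\]
\begin{defin}
Two points $x,x'\in\T^d$ are {\bf adjacent} if $x-x'\in\pi(B(Q))$. A finite set $Y\subset\T^d$ is a {\bf cluster} with centre $x_0$ if every point of $Y$ can be reached from $x_0$ in at most $h$ steps between adjacent points.
\end{defin}
Adjacency is symmetric, and each point is adjacent to itself. We identify $y\in\R^d$ with $(y,0)\in\G$.
\begin{lemma}\label{lift}
Let $\lambda$ be large in terms of $h$.

(i) If $x$ and $x'$ are not adjacent, then $\rho(x-x'+y/\lambda)\ll_hQ^{-1/5}$ for $|y|\leq2$.

(ii) Let $Y$ be a cluster with centre $x_0$. There are points $z_x\in\G$, $x\in Y$, such that $\pi(z_x)=x-x_0$ and
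\[
\rho(x-x'+y/\lambda)=k(z_x-z_{x'}+y)+O_h(Q^{-1/5})
\]
for all $x,x'\in Y$ and $|y|\leq2$. If $Y$ is $\lambda^{-1}$-separated, then the $z_x$ are distinct and form a separated set.
\end{lemma}
\begin{proof}
(i) The point $x-x'+y/\lambda$ does not lie in $\pi(B(Q/2))$. Apply Lemma \ref{arcs} with parameter $Q/2$, and with $\eps$ small in terms of $h$.

(ii) We claim that
\begin{equation}\label{freiman}
w_1,\dots,w_n\in B(Q),\quad n\leq2h+1,\quad\pi\Big(\sum_iw_i\Big)=0\quad\Longrightarrow\quad\sum_iw_i=0.
\end{equation}
Write $\sum_iw_i=(t,\theta)$. Then $\ord\theta\leq Q^n$, so either $\theta=0$ or $\theta$ is at distance at least $Q^{-n}$ from $0$ in $\T^d$. On the other hand $|t|/\lambda\leq nQ/\lambda<Q^{-n}$, because $Q^{2h+2}\leq\lambda^{2/5}$. Hence $\theta=0$. Then $t/\lambda$ is an integer vector of length less than $1$, so $t=0$.

For each $x\in Y$ choose a path of at most $h$ steps from $x_0$ to $x$. Lift each step to $B(Q)$, and let $z_x$ be the sum of these lifts. Then $\pi(z_x)=x-x_0$, which also proves the last assertion of the lemma.

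Suppose that $x,x'\in Y$ are adjacent, say $x-x'=\pi(w)$ with $w\in B(Q)$. By \eqref{freiman} we have $z_x-z_{x'}=w$. Thus $z_x-z_{x'}+y\in B(2Q)$, and Lemma \ref{arcs} gives the required formula.

If $x$ and $x'$ are not adjacent, then $z_x-z_{x'}+y\notin B(Q/2)$. In this case both sides of the formula are $O_h(Q^{-1/5})$, by (i) and \eqref{kdecay}.
\end{proof}

\subsection{Selecting clusters}
\begin{lemma}[cf.\ \cite{Aw}]\label{select}
Every set $X\subset\T^d$ of $n\geq1$ points contains disjoint clusters $Y_1,\dots,Y_J$ such that no two points in different clusters are adjacent, and $\sum_i|Y_i|\geq n^{1-1/h}$.
\end{lemma}
\begin{proof}
We repeat the following step until no points remain. Pick a remaining point $x_0$. Let $D_j$ be the ball of radius $j$ about $x_0$ in the adjacency graph on the remaining points. Since $|D_0|=1$ and $|D_h|\leq n$, some $j<h$ satisfies $|D_{j+1}|\leq n^{1/h}|D_j|$. Keep $D_j$ as a cluster, and remove all of $D_{j+1}$ from the remaining points.

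No point surviving this step is adjacent to $D_j$. Moreover, each step keeps a proportion at least $n^{-1/h}$ of the points that it removes.
\end{proof}

\subsection{Counting the peaks}
\begin{proof}[Proof of Theorem \ref{large}]
Choose $r_1\in(p_*,r)$, and then an integer $h$ with $r_1\leq r(1-1/h)$. Put $c=1/(200h)$, so that $\eta^2\geq Q^{-1/10}$. A $\lambda^{-1}$-separated set has $O(\lambda^d)$ points, so we may assume that $\lambda$ is large.

Let $X$ be a nonempty set as in the theorem. Let $Y=\bigcup_iY_i$ be the union of the clusters given by Lemma \ref{select}. Choose $c_x$ of modulus $1$ with $c_xf(x)=|f(x)|$. The Cauchy--Schwarz inequality in $\mu$ gives
\[
\eta^2|Y|^2\leq\frac1{\cN}\Big|\sum_{\mu\in\cE}a_\mu\sum_{x\in Y}c_xe(\mu\cdot x)\Big|^2\leq\sum_{x,x'\in Y}c_x\overline{c_{x'}}\,\rho(x-x').
\]
By Lemma \ref{lift} with $y=0$, the right-hand side equals
\[
\sum_i\sum_{x,x'\in Y_i}c_x\overline{c_{x'}}\,k(z_x-z_{x'})+O(Q^{-1/5}|Y|^2).
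\]
For large $\lambda$ the error term is at most $\frac12\eta^2|Y|^2$. Apply Lemma \ref{global} (ii) to each cluster. Since $2/r_1'\geq1$, we obtain
\[
\eta^2|Y|^2\ll\sum_i|Y_i|^{2/r_1'}\leq|Y|^{2-2/r_1}.
\]
Hence $|X|^{1-1/h}\leq|Y|\ll\eta^{-r_1}$, and so $|X|\ll\eta^{-r}$.
\end{proof}

\section{Proof of Theorem \ref{removal}}\label{removalsec}
In this section $\T^d$ carries the rescaled measure $d_\lambda x:=\lambda^d\,dx$. For $f$ as in \eqref{eigen} with $\sum_\mu|a_\mu|^2=1$, we write $\varphi=\cN^{-1/2}f$, so that $|\varphi|\leq1$. Put
\[
\Lambda_p(m):=\cN^{-1/2}\lambda^{d/p}M_p(m)=\sup_\varphi\|\varphi\|_{L^p(d_\lambda x)}.
\]
We must show that $\Lambda_p(m)=\fc_p(m)+o(1)$. For integrable $v$ we have
\begin{equation}\label{dual}
\sup_\varphi\Big|\int\varphi\,\overline v\,d_\lambda x\Big|^2=\iint\rho(x-x')\,v(x')\overline{v(x)}\,d_\lambda x\,d_\lambda x'=:\mathcal B(v).
\end{equation}
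By duality, $\Lambda_p(m)^2$ is the supremum of $\mathcal B(v)$ over the unit ball of $L^{p'}(d_\lambda x)$.

\subsection{The contribution of the small values}
\begin{lemma}\label{small}
Suppose that \eqref{lossy} holds at $p_0\geq p_*$, and let $p_0<r<p$. Uniformly in $\varphi$ and in $0<\eta\leq1$, as $m\to\infty$,
\[
\int_{|\varphi|<\eta}|\varphi|^p\,d_\lambda x\ll\eta^{p-r}+o(1).
\]
\end{lemma}
\begin{proof}
Let $c$ be the constant of Theorem \ref{large}. The hypothesis and \eqref{count} give $\int|\varphi|^{p_0}d_\lambda x\ll\lambda^\eps$. The set where $|\varphi|<\lambda^{-c}$ therefore contributes $O(\lambda^{\eps-c(p-p_0)})$, which is $o(1)$ for small $\eps$.

For $t\geq\lambda^{-c}$, take a maximal $\lambda^{-1}$-separated subset of $\{|\varphi|\geq t\}$. By Theorem \ref{large}, this level set is covered by $O(t^{-r})$ balls of radius $\lambda^{-1}$. Its $d_\lambda x$-measure is thus $O(t^{-r})$. Summing over dyadic $t$ between $\lambda^{-c}$ and $\eta$ gives the remaining contribution $O(\eta^{p-r})$.
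\end{proof}

\subsection{The upper bound}
Assume the hypotheses of Lemma \ref{small}, fix $0<\eta\leq1$, and let $\lambda$ be large in terms of $\eta$. Let $E=\{|\varphi|\geq\eta\}$, and let $X$ be a maximal $\lambda^{-1}$-separated subset of $E$. By Theorem \ref{large}, $|X|\leq h$ for an integer $h=h(\eta)$ that is independent of $m$ and $\varphi$. We define adjacency using this $h$. The connected components $Y_1,\dots,Y_J$ of the adjacency graph on $X$ are then clusters. Let $z_x$ be the lifts given by Lemma \ref{lift}.

Split $E$ into disjoint measurable sets $E_x$, $x\in X$, with $E_x$ contained in the ball of radius $\lambda^{-1}$ about $x$. Let $v$ be supported in $E$, with norm $1$ in $L^{p'}(d_\lambda x)$. For each $i$ define $u_i$ on $\G$ by
\[
u_i(z_x+y)=v(x+y/\lambda)\qquad\text{if }x\in Y_i,\ \ |y|\leq1,\ \ x+y/\lambda\in E_x,
\]
and by $u_i=0$ elsewhere. This is unambiguous, because $\pi(z_x+y)$ determines $x+y/\lambda$ and the sets $E_x$ are disjoint. The measure $dy$ corresponds to $d_\lambda x$, so $\sum_i\|u_i\|_{p'}^{p'}=1$. By H\"older's inequality we also have $\int|v|\,d_\lambda x\ll_\eta1$.

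Lemma \ref{lift} and Lemma \ref{global} (i) now give
\[
\mathcal B(v)=\sum_i\langle k*u_i,u_i\rangle+O_\eta(Q^{-1/5})\leq\fc_p(m)^2\sum_i\|u_i\|_{p'}^2+O_\eta(Q^{-1/5}).
\]
Since $p'<2$, the last sum is at most $1$. By \eqref{dual} and duality, it follows that $\int_E|\varphi|^p\,d_\lambda x\leq\fc_p(m)^p+o(1)$, uniformly in $\varphi$. Adding the bound of Lemma \ref{small}, we find
\[
\limsup_{m\to\infty}\big(\Lambda_p(m)^p-\fc_p(m)^p\big)\leq O(\eta^{p-r}).
\]
Letting $\eta\to0$ proves that $\Lambda_p(m)\leq\fc_p(m)+o(1)$.

\subsection{The lower bound}
Here we assume only that $p_*<p<\infty$. We write $\kappa^{(m)}$ and $k^{(m)}$ to display the dependence on $m$. It suffices to show that every sequence of admissible $m\to\infty$ has a subsequence along which $\Lambda_p(m)\geq\fc_p(m)-o(1)$.

By \eqref{kappadecay} and a diagonal argument, we may pass to a subsequence along which $\kappa^{(m)}$ converges uniformly on $\Gamma$. The operators $u\mapsto k^{(m)}*u$ then form a Cauchy sequence in the norm $L^1\to L^\infty$. For $r\in(p_*,p)$, they are uniformly bounded from $L^{r'}$ to $L^r$, by Lemma \ref{global} and Proposition \ref{euler}. By the Riesz--Thorin theorem, they form a Cauchy sequence in the norm $L^{p'}\to L^p$.

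Consequently, for each $\delta>0$ there is a single bounded, compactly supported function $u$ on $\G$, with $\|u\|_{p'}=1$, such that
\[
\langle k^{(m)}*u,u\rangle\geq\fc_p(m)^2-\delta
\]
for all large $m$ in the subsequence. For large $m$ the map $\pi$ is injective on the support of $u$. Define $v(\pi(z))=u(z)$ for $z$ in this support, and $v=0$ elsewhere. Then $v$ has norm $1$ in $L^{p'}(d_\lambda x)$.

Lemma \ref{arcs}, with $Q=\lambda^{1/4}$, shows that
\begin{equation}\label{compact}
\rho\circ\pi-k^{(m)}\to0\quad\text{uniformly on compact subsets of }\G.
\end{equation}
Therefore
\[
\Lambda_p(m)^2\geq\mathcal B(v)=\langle k^{(m)}*u,u\rangle+o(1)\geq\fc_p(m)^2-\delta+o(1).
\]
As $\delta$ is arbitrary, this completes the proof of Theorem \ref{removal}.\qed

\subsection{A note on the critical exponent}\label{critical}
\begin{prop}
If $d\geq4$ is even, then $M_{p_*}(m)$ is unbounded. In other words, \eqref{lossfree} fails at $p=p_*$.
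\end{prop}
\begin{proof}
Let $\ell$ be an odd prime that divides $m$ exactly once. By Hensel's lemma, the reduction of $\nu_\ell$ modulo $\ell$ is uniform on the nonzero solutions of $|s|^2\equiv0$. There are $\ell^{d-1}+O(\ell^{d/2})$ of these. Let $b$ be one of them. Since $d$ is even, the evaluation of Gauss sums gives
\[
\sum_{\substack{s\bmod\ell\\|s|^2\equiv0}}e(b\cdot s/\ell)=\pm(\ell-1)\ell^{d/2-1}.
\]
Hence $|\kappa_\ell(b/\ell)|\gg\ell^{1-d/2}$. As $p_*(d/2-1)=d$, there is a constant $c_0=c_0(d)>0$ such that
\[
\sum_{\ell\theta=0}|\kappa_\ell(\theta)|^{p_*}\geq1+c_0/\ell.
\]
Fix $L$, and let $m\to\infty$ through odd integers divisible exactly once by each odd prime up to $L$. Taking $\varphi=\rho$ and using \eqref{compact}, we get
\[
\liminf\Lambda_{p_*}(m)^{p_*}\geq\int_{|y|\leq1}|\widehat\sigma(y)|^{p_*}dy\cdot\prod_{2<\ell\leq L}\Big(1+\frac{c_0}\ell\Big).
\]
The product tends to infinity with $L$, and $M_{p_*}(m)\gg\Lambda_{p_*}(m)$ by \eqref{count}.
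\end{proof}

\appendix
\section{The Euler factors: proof of Proposition \ref{euler}}\label{localsec}
This appendix uses only Section \ref{prelim}. We begin with a cruder estimate, whose error term is not summable over the primes.
\begin{lemma}\label{crude}
For $r$ and $\gamma$ as in Proposition \ref{euler}, we have $R_\ell(r,m)\leq1+O(\ell^{-1}+\ell^{-\gamma})$.
\end{lemma}
\begin{proof}
For a positive integer $n$, let $\omega_n$ be the weak limit of the measures $\ell^j\mathbf 1_{\{|s|^2\equiv n\bmod\ell^j\}}\,ds$ on $\Z_\ell^d$. Thus $\nu_\ell=\fS_\ell^{-1}\omega_m$. The bound \eqref{gauss} holds with any $n$ in place of $m$. So $\omega_n$ exists, has mass $1+O(\ell^{-1})$, and satisfies
\begin{equation}\label{omegadecay}
\widehat{\omega_n}(\theta)\ll(\ord\theta)^{-(d-2)/2}.
\end{equation}

Let $P=\Z_\ell^d\setminus\ell\Z_\ell^d$, and let $\omega_n^*$ be the restriction of $\omega_n$ to $P$. A change of variables shows that the restriction of $\omega_n$ to $\ell^i\Z_\ell^d$ is zero unless $\ell^{2i}\mid n$. In that case it is $\ell^{-i(d-2)}$ times the image of $\omega_{n/\ell^{2i}}$ under $s\mapsto\ell^is$. In particular,
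\[
\widehat{\omega_n^*}(\theta)=\widehat{\omega_n}(\theta)-\mathbf 1_{\ell^2\mid n}\,\ell^{2-d}\,\widehat{\omega_{n/\ell^2}}(\ell\theta),
\]
so \eqref{omegadecay} also holds for $\omega_n^*$.

A congruence $t^2\equiv a\bmod\ell^J$ has at most four solutions $t$ that are units. Integrating first over a unit coordinate of $s$, we obtain
\begin{equation}\label{ball}
\omega_n^*(s+\ell^j\Z_\ell^d)\leq4\ell^{-j(d-1)},\qquad j\geq1.
\end{equation}

Let $A_n$ be the norm of the map $g\mapsto\widehat{g\omega_n^*}$ from $L^2(\omega_n^*)$ to $L^r(\Gamma_\ell)$. Then $A_n^2$ is the norm of convolution with $\widehat{\omega_n^*}$ from $L^{r'}$ to $L^r$. Write $\widehat{\omega_n^*}=\sum_{j\geq0}W_j$, where $W_j$ is supported on the elements of order $\ell^j$. Convolution with $W_0$ is multiplication by the mass of $\omega_n^*$, which is at most $1+O(\ell^{-1})$.

For $j\geq1$ we have $\|W_j\|_\infty\ll\ell^{-j(d-2)/2}$. The Fourier multiplier of $W_0+\dots+W_j$ is $\ell^{jd}\omega_n^*(s+\ell^j\Z_\ell^d)$. By \eqref{ball}, convolution with $W_j$ therefore has norm $O(\ell^j)$ on $L^2$. By interpolation, its norm from $L^{r'}$ to $L^r$ is
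\[
\ll\ell^{-j\frac{d-2}2(1-\frac2r)}\,\ell^{\frac{2j}r}=\ell^{-j\gamma}.
\]
Summing over $j$ gives $A_n\leq1+O(\ell^{-1}+\ell^{-\gamma})$, uniformly in $n$.

Finally, split $\omega_m$ into its restrictions to the sets $\ell^iP$ with $\ell^{2i}\mid m$. Multiplication by $\ell^i$ is $\ell^{id}$-to-one on $\Gamma_\ell$. The extension operator of the $i$-th piece therefore has norm
\[
\ell^{-i(d-2)/2}\,\ell^{id/r}A_{m/\ell^{2i}}=\ell^{-i\gamma}A_{m/\ell^{2i}}.
\]
Thus $R_\ell(r,m)\leq\fS_\ell^{-1/2}\sum_i\ell^{-i\gamma}A_{m/\ell^{2i}}$. The lemma follows from \eqref{density} and the bound $\fS_\ell\gg1$.
\end{proof}

\begin{lemma}\label{off}
We have $\sum_{\theta\neq0}|\kappa_\ell(\theta)|^r\ll\ell^{-1-r\gamma}$.
\end{lemma}
\begin{proof}
If $q$ is a power of $\ell$, the set where $q$ divides $|s|^2-m$ has Haar measure $q^{-1}\sum_{q'\mid q}K_{q'}(0)\ll q^{-1}$. For $q=\ell^j$ with $j\geq1$ we have $c_q(t)=q\mathbf 1_{q\mid t}-(q/\ell)\mathbf 1_{(q/\ell)\mid t}$. Parseval's identity then gives
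\[
\|K_q\|_2^2=\int c_q(|s|^2-m)^2\,ds\ll q.
\]
Combining this with \eqref{gauss}, we get
\[
\|K_q\|_r^r\ll q^{1+(1-d/2)(r-2)}=q^{-1-r\gamma}.
\]
Since $K_1$ is supported at $0$, the lemma follows from \eqref{kappal} and the triangle inequality in $L^r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{euler}]
The choice $g=1$ gives $R_\ell(r,m)\geq1$. By Lemma \ref{crude}, there is a constant $C\geq1$ with $R_\ell(r,m)\leq C$ for all $\ell$ and $m$. We may therefore assume that $\ell$ is large.

Let $\|g\|_{L^2(\nu_\ell)}=1$ and $F=\widehat{g\nu_\ell}$. Since $F\in L^r(\Gamma_\ell)$, its modulus attains a maximum $a\leq1$. After multiplying $g$ by a character and by a unimodular constant, we have $F(0)=a$. Then $g-a$ has norm $b:=\sqrt{1-a^2}$ in $L^2(\nu_\ell)$, and so $\|F-a\kappa_\ell\|_r\leq Cb$. We separate the term $\theta=0$, and use $a^r\leq1-b^2$ together with Lemma \ref{off}. This gives
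\[
\|F\|_r^r\leq1-b^2+(2Cb)^r+O(\ell^{-1-r\gamma}).
\]
Define $b_0\in(0,1)$ by $(2C)^rb_0^{r-2}=1$. If $b\leq b_0$, we conclude that $\|F\|_r^r\leq1+O(\ell^{-1-r\gamma})$.

If $b>b_0$, fix $r_1\in(p_*,r)$. Then
\[
\|F\|_r^r\leq a^{r-r_1}\|F\|_{r_1}^{r_1}\leq(1-b_0^2)^{(r-r_1)/2}\,R_\ell(r_1,m)^{r_1}.
\]
By Lemma \ref{crude}, $R_\ell(r_1,m)\to1$ as $\ell\to\infty$, uniformly in $m$. The right-hand side is thus at most $1$ for large $\ell$. In both cases $\|F\|_r\leq1+O(\ell^{-1-r\gamma})$, as required.
\end{proof}

\end{document}
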